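\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\res}{\operatorname{res}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}

\begin{document}
\title{Removable and non-removable singularities\\ of minimal laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an isolated singularity of a minimal lamination of a Riemannian three-manifold is removable if the second fundamental form is at most $c\,d^{-1}\sqrt{\log(1/d)}$, where $d$ is the distance to the singularity and $c$ is a universal constant. We then disprove the Fundamental Singularity Conjecture of Meeks, P\'erez and Ros, by constructing a minimal lamination of $\R^3-\{\vec0\}$ that does not extend across the origin. The construction also gives a complete, embedded minimal surface in $\R^3$ which is not proper.
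\end{abstract}

\section{Introduction.}

Limits of embedded minimal surfaces are often laminations defined only outside a small set, and one needs to know when that set can be removed. We study this question for a single point, first in a ball of a three-manifold and then in the whole of $\R^3$.

We begin with some notation. If $p$ is a point of a Riemannian three-manifold $N$, then $d$ is the distance to $p$ and $B_N(p,r)=\{d<r\}$. The norm of the second fundamental form of the leaves of a lamination $\lc$ is written $|\sigma_\lc|$, or just $|\sigma|$. In $\R^3$ we put $\B(r)=\{|x|<r\}$, $\Pi=\{x_3=0\}$ and $H^+=\{x_3>0\}$.

The Local Removable Singularity Theorem of Meeks, P\'erez and Ros~\cite{mpr} says that a minimal lamination of a punctured ball extends across the puncture when $|\sigma_\lc|\,d$ is bounded. Our first result weakens this hypothesis.

\begin{theorem}[Logarithmic Removable Singularity Theorem]\label{t1}
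There is a universal constant $c>0$ with the following property. If a minimal lamination $\lc$ of $B_N(p,r)-\{p\}$ satisfies
\begin{equation}\label{hyp}
|\sigma_\lc|\,d\le c\sqrt{\log(1/d)}
\end{equation}
near $p$, then $\lc$ extends to a minimal lamination of $B_N(p,r)$.
\end{theorem}

The theorem becomes false if the right-hand side of (\ref{hyp}) is replaced by a large multiple of $\log(1/d)$; see Section~\ref{s2}. Other local examples of non-removable singularities are due to Colding and Minicozzi~\cite{cm1}, and rates of blow-up were studied by Breiner and Kleene~\cite{bk,kl}.

For laminations of all of $\R^3$, no curvature hypothesis was expected to be needed. The {\it Fundamental Singularity Conjecture} (Conjecture~5.1 in~\cite{mpr}, see also~\cite{mpr2}) asserts that a minimal lamination of $\R^3-\mathcal S$ extends across $\mathcal S$ whenever $\mathcal S$ is closed and has zero one-dimensional Hausdorff measure. It fails already for one point.

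\begin{theorem}[Non-removable Singularity Theorem]\label{t2}
For every $\ve>0$ there is a connected, complete minimal surface $M$, properly embedded in $H^+$, such that:
\begin{enumerate}
\item $\lc=M\cup(\Pi-\{\vec0\})$ is a minimal lamination of $\R^3-\{\vec0\}$.
\item $\lc$ does not extend to a lamination of $\R^3$.
\item $|\sigma_\lc|\,|x|^{1+\ve}$ is bounded in $\B(1)-\{\vec0\}$.
\end{enumerate}
\end{theorem}

By item~3, the power of $d$ in (\ref{hyp}) cannot be increased even for global laminations. Leaving out the necks of $M$ that converge to the origin, we obtain a second example.

\begin{theorem}\label{t3}
There is a connected, complete, embedded minimal surface $M\subset H^+$ whose closure is a minimal lamination of $\R^3$ with the two leaves $M$ and $\Pi$. In particular, $M$ is not proper in $\R^3$.
\end{theorem}

A complete embedded minimal surface in $\R^3$ is known to be proper if it has finite topology (Colding and Minicozzi~\cite{cm2}), positive injectivity radius (Meeks and Rosenberg~\cite{mr}), or finite genus and countably many ends (Meeks, P\'erez and Ros~\cite{mpr3}). Non-proper examples of infinite genus have been expected on heuristic grounds, going back to Meeks; see~\cite{amt}. In $\R^n$, $n\ge4$, non-proper examples were constructed by Aryan and McWeeney~\cite{am}. Our surfaces have infinite genus and unbounded curvature, as the structure theorems in~\cite{mpr2} require.

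We build $M$ by joining horizontal planes with catenoidal necks. This method and its balancing condition are due to Traizet~\cite{tr1}. The closest earlier examples are his properly embedded surface with unbounded curvature~\cite{tr2} and those of Morabito and Traizet~\cite{mt}. Our rings of necks resemble Karcher's saddle towers~\cite{ka}, bent along circles as in the desingularization of coaxial catenoids and planes by Kapouleas~\cite{kap}. The new point is a configuration in which infinitely many sheets fit in a finite height. We prove all the gluing results that we use.

Two questions remain open. We do not determine the critical power of the logarithm in Theorem~\ref{t1}, which lies in $[\frac12,1]$. We also do not settle the conjecture of Gulliver and Lawson~\cite{gl}, which concerns surfaces that are {\it properly} embedded in a punctured ball.

The paper is arranged in two independent parts. Section~\ref{s2} collects known results, Section~\ref{s3} gives a curvature estimate for nearby sheets, and Section~\ref{s4} proves Theorem~\ref{t1}. In Section~\ref{s5} we describe the configurations of necks, in Section~\ref{s6} we solve the period problem, and in Section~\ref{s7} we prove Theorems~\ref{t2} and~\ref{t3}.

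\section{Preliminaries and an example.}\label{s2}

Laminations and limit leaves are defined as in Section~2 of~\cite{mpr}. We will use the following results.
\begin{description}
\item[(A)] A minimal lamination of $B_N(p,r)-\{p\}$ with $|\sigma|\,d$ bounded near $p$ extends across $p$ (Theorem~1.1 in~\cite{mpr}).
\item[(B)] Let $L$ be a connected, stable, two-sided minimal surface immersed in $\R^3-\{\vec0\}$, whose divergent paths of finite length all tend to $\vec0$. Then $\overline L$ is a plane (Lemma~3.3 in~\cite{mpr}).
\item[(C)] The closure of the union of the limit leaves of a minimal lamination of $B_N(p,r)-\{p\}$ is a minimal lamination of $B_N(p,r)$ (Corollary~7.1 in~\cite{mpr}).
\item[(D)] A properly embedded minimal surface $M\subset B_N(p,r)-\{p\}$ has finite area near $p$ and is stationary across $p$~\cite{hl}. By monotonicity it has a density $\Theta$ at $p$, its blow-up limits are cones of density $\Theta$, and $|\nabla^\perp d|^2d^{-2}$ is integrable on $M$ near $p$. If $\Theta=1$, then $\overline M$ is smooth at $p$~\cite{al}.
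\end{description}

\noindent{\sc Example.} This is a quantitative form of Example~I in~\cite{mpr}. For $n\ge1$, take the vertical catenoid with center $(0,0,4^{-n})$ and waist radius $\tau_n=4^{-n}/(10n)$. Its part in $\B(1)$ satisfies $|x_3-4^{-n}|\le\tau_n\log(2/\tau_n)<\frac12 4^{-n}$, so these parts are disjoint. Together with the punctured disk in $\Pi$, they form a lamination that does not extend across $\vec0$. On the $n$-th catenoid $|\sigma|=\sqrt2\,\tau_n/(x_1^2+x_2^2)$, which gives $|\sigma|\,|x|\le C\log(1/|x|)$ in $\B(\frac12)$.

\section{A curvature estimate for nearby sheets.}\label{s3}

In this section and the next, $\lc$ satisfies (\ref{hyp}) with $0<c\le1$. We put $t=\log(1/d)$ and $\omega=c\sqrt t$. We let $\widetilde g$ be the metric multiplied by $d^{-2}$; for this metric $t$ is $1$-Lipschitz. Constants $C$ are independent of $N,\lc,c$. Statements are made in a neighborhood of $p$ that may depend on all these data. Intrinsic balls in the leaves are denoted by $B(x,\rho)$.

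Put $\ell=\delta d/\omega$, where $\delta>0$ is small and universal. By (\ref{hyp}), $B(x,10\ell(x))$ is a graph of small slope over its tangent plane. A {\it gap} at $x\in\lc$ is a number $w\in(0,\delta\ell(x))$, together with a unit normal $\nu$, such that $\exp_x(w\nu)\in\lc$. Disjoint graphs of bounded curvature that come close to each other are almost parallel. This has two standard consequences.
\begin{itemize}
\item If a point of $\lc-B(x,\ell(x))$ is at distance $e<\delta\ell(x)/2$ from $x$, then $x$ has a gap $w\le2e$.
\item A gap extends to a positive function $w$ near $x$ whose normal graph lies in a leaf. By the Harnack inequality, $|\nabla\log w|\le C/\ell$.
\end{itemize}
Thus the gaps form a two-sided surface which is locally isometric to the leaves.

Sometimes we will also be given a smooth minimal disk $D\ni p$ with $D-\{p\}\subset\lc$. Let $u$ be the distance to $D$. The ambient Laplacian of $u$ is $O(u)$, and the ambient gradient of $u$ lies in the kernel of its Hessian. Therefore, on $\lc-D$,
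\begin{equation}\label{lapu}
|\Delta u|\le C_D(u+|\nabla u|^2),\qquad |\nabla\log u|\le C/\ell .
\end{equation}
Here $C_D$ depends on $N$ and $D$, and the second inequality follows from the first by the Harnack inequality.

\begin{lemma}\label{gap}
For each $\eta>0$ there is $K\ge1$, depending only on $\eta$, such that every gap with $w\le d\,t^{-K}$ at a point close enough to $p$ satisfies
\[
q:=d\left(|\sigma|+|\nabla\log w|+|\nabla\log u|\right)<\eta .
\]
The last term is included only if $D$ is given and the point is not in $D$.
\end{lemma}

\begin{proof}
Otherwise, for each $n$ some lamination has gaps arbitrarily close to its puncture with $w\le d\,t^{-n}$ and $q\ge\eta$. Choose one at a point $x_0$ with $t_0=t(x_0)\ge e^n$. We take $t_0$ so large that, on $\{t\ge t_0/2\}$, the ambient metrics at scale $d$ become Euclidean and $C_Dd\to0$ as $n\to\infty$.

We use a point-picking argument on the surface of gaps. If $q$ reaches $2q(x_i)$ within $\widetilde g$-distance $\sqrt n/q(x_i)$ of $x_i$, let $x_{i+1}$ be a nearest such point. The total distance covered is at most $2\sqrt n/\eta$, and $\log w$ changes by at most $2\sqrt n$ in each step. Since $q\le C\sqrt t$ at every gap, there are at most $\log t_0$ steps. Hence $w/d\le t_0^{-n/2}$ throughout, so $w$ can indeed be continued as a gap. We end at a point $x$ such that $q\le2q(x)$ on the $\widetilde g$-ball of radius $\sqrt n/q(x)$ about $x$.

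Rescale about $x$ by $q(x)/d(x)$. The puncture is now at distance $q(x)\ge\eta$, and the rescaled gaps tend to zero. A subsequence converges smoothly to a two-sided minimal immersion in $\R^3$ that is complete, or complete outside one point. The functions $w/w(x)$ converge to a positive Jacobi function. By (\ref{lapu}), the functions $u/u(x)$ converge in $C^1$ to a positive harmonic function. By (B), the limit covers a plane or a punctured plane, so its universal cover is conformally $\C$. Both limit functions are then constant. But $|\sigma|+|\nabla\log w|+|\nabla\log u|=1$ at the base point after rescaling, a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{t1}.}\label{s4}

By (A), it is enough to prove that $|\sigma|\,d$ is bounded near $p$. There are two cases.

\medskip
{\sc Case I:} {\bf The limit leaves of $\lc$ do not accumulate at $p$.}
\medskip

\noindent
Then $\lc$ is a properly embedded surface $M$ in a smaller punctured ball, and (D) applies. Suppose that $|\sigma|\,d$ is unbounded. Let $\mathcal A$ be the closed, unbounded set of values of $t$ at points of $M$ where $|\sigma|\,d\ge1$.

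\begin{assertion}
The complement of $\mathcal A$ has components $(a_n,b_n)$ with $a_n\to\infty$ and $(b_n-a_n)/\log a_n\to\infty$.
\end{assertion}

\begin{proof}
For large $a\in\mathcal A$, let $y$ maximize $(1-|t-a|)\,|\sigma|\,d$ on $M\cap\{|t-a|\le1\}$. The maximum is at least $1$. So the intrinsic ball of radius $1/(10|\sigma|(y))$ about $y$ lies in this region, and $|\sigma|\le2|\sigma|(y)$ on it. The integral of $|\nabla^\perp d|^2$ over the ball is at least $c'|\sigma|(y)^{-2}$, with $c'>0$ independent of $a$. Indeed, otherwise a rescaled limit would be a non-flat minimal disk tangent to a radial or constant vector field, whereas cones and cylinders have zero Gaussian curvature. By (\ref{hyp}),
\[
\int_{M\cap\{|t-a|\le1\}}|\nabla^\perp d|^2d^{-2}\ge\frac{c'}{2a}.
\]
By (D), the sum of $1/n$ over the integers $n$ with $[n,n+1]\cap\mathcal A\ne\emptyset$ is finite. If the assertion failed, each large interval $[2^i,2^{i+1}]$ would contain at least a fixed multiple of $2^i/i$ such integers, and the sum would diverge.
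\end{proof}

Let $a_n'=a_n+\log a_n$ and $b_n'=b_n-\log a_n$. Blow-ups of $M$ at levels $t\in[a_n',b_n']$ have locally bounded area and curvature in $\R^3-\{\vec0\}$. They subconverge smoothly to an embedded minimal cone, hence to a plane with multiplicity $\Theta$. By (D), $\Theta\ge2$. So $M\cap\{a_n'\le t\le b_n'\}$ consists of $\Theta$ annuli on which $|\nabla d|\to1$. Each has normal separation $w=o(d)$ from an adjacent one. Positive harmonic functions on a punctured plane are constant, so $d\,|\nabla\log w|\to0$ uniformly. Integrating along the gradient lines of $d$, we obtain at the level $t=a_n'$
\[
w/d\le e^{-(b_n'-a_n')/2}=a_n^{-K_n},\qquad K_n\to\infty .
\]

By Lemma~\ref{gap} and continuity, $w\le d\,t^{-K_n/2}$ and $|\sigma|\,d\to0$ at all points within intrinsic $\widetilde g$-distance $3\log a_n$ of this level. The integrability in (D) then forces $|\nabla^\perp d|\to0$ within distance $2\log a_n$. Thus the annuli continue, transversely to the distance spheres, as far as $t=a_n-1$. They give $\Theta$ components of $M\cap\{|t-a_n|<1\}$, each subconverging after rescaling to a flat annulus centered at the origin. These account for all the area of a cone of density $\Theta$ in this region. However, a point with $t=a_n$ and $|\sigma|\,d\ge1$ lies on a further component. By monotonicity, the rescaled area of that component is bounded away from zero. This contradiction settles Case~I.

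\medskip
{\sc Case II:} {\bf The limit leaves of $\lc$ accumulate at $p$.}
\medskip

\noindent
By (C), there is a disk $D$ as in Section~\ref{s3}. On one side of $D$ we use Fermi coordinates $(z,u)$, where $z$ is a normal coordinate on $D$ centered at $p$. We work in a small cylinder $\{|z|<3r_1,\ 0<u<r_1\}$ and put $U=\log(1/u)\ge t$. Call a point of $\lc$ {\it steep} if $d\,|\nabla U|\ge\eta$, where the small universal constant $\eta$ is fixed in the proof of Assertion~\ref{count}. We will show that there are no steep points near $p$.

By Lemma~\ref{gap}, a steep point has no gap $w\le d\,t^{-K}$. In particular $u\ge\frac12d\,t^{-K}$ there, so
\begin{equation}\label{Ut}
t\le U\le t+K\log t+1\qquad\text{at steep points.}
\end{equation}
Let $Y$ be a maximal set of steep points for which the balls $B(y,\ell(y))$ are disjoint. The balls $B(y,3\ell(y))$ cover the steep points. Each $y\in Y$ is at ambient distance at least $\frac12d\,t^{-K}$ from the rest of $Y$. Comparing $\widetilde g$-volumes, we get for large $i$
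\begin{equation}\label{poly}
n_i:=\#\{y\in Y\mid 2^i\le U(y)<2^{i+1}\}\le2^{Ci}.
\end{equation}
Let $M$ be obtained from $\lc\cap\{|z|<r_1,\ 0<u<r_1\}$ by deleting the leaves that are graphs over the whole disk $\{|z|<r_1\}$ and have no steep point.

\begin{assertion}\label{count}
For $T=2^i$ large,
\[
\int_{M\cap\{T/4\le U\le8T\}}\left(|\nabla U|^2+d^{-2}\right)\le CT\max_{|i'-i|\le4}n_{i'} .
\]
\end{assertion}

\begin{proof}
By (\ref{lapu}), each ball $B(y,3\ell(y))$ contributes at most $C$, and $U$ varies by at most $C$ on it. Now let $x\in M$ be a non-steep point with $U(x)$ large. Take the largest $\rho\le2r_1$ such that a neighborhood $G_x$ of $x$ in its leaf is a graph without steep points over $\{|z-z(x)|<\rho\}$. On $G_x$ the slope is at most $2\eta$, and $|dU|\le C\eta\,|dz|/\max(|z|,u)$. Along any segment in the unit disk,
\[
\int\frac{|dz|}{\max(|z|,e^{-2U(x)})}\le CU(x).
\]
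So for $\eta$ small, a continuity argument gives $\frac12U(x)<U<2U(x)$ on $G_x$. In particular, $G_x$ stays away from $p$ and extends as a graph slightly beyond its boundary. As $x\in M$, we have $\rho<2r_1$. Hence $\partial G_x$ contains a steep point $x'$. We say that $x$ is in the {\it cell} of $y\in Y$ if some such $x'$ lies in $B(y,3\ell(y))$. In that case $\frac13U(y)\le U(x)\le3U(y)$. Since the slope at $x'$ is small, $B(y,3\ell(y))$ is contained in a graph $G^y\subset\lc$ over a round disk.

We claim that $z$ is injective on each cell. Two graphs in $\lc$ over convex sets that share a point agree over the intersection of their domains. Let $x_1,x_2$ be in the cell of $y$, with $z(x_1)=z(x_2)$ and $\rho_1\le\rho_2$. Then $\overline{G_{x_2}}$ meets $G^y$, and both domains contain $z(x_1')$. So $x_1'\in\overline{G_{x_2}}$, whence $G_{x_1}\subset G_{x_2}$ and $x_1=x_2$.

On a cell we have $|\nabla U|\le1/d$. By the claim, the cell of $y$ contributes at most
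\[
C\int_{|z|<1}\max(|z|,e^{-3U(y)})^{-2}\le CU(y).
\]
Summing over $y$ proves the assertion.
\end{proof}

Let $\varphi=\alpha(U/T)\beta(t/T)$. Here $\alpha$ is a cutoff supported in $[\frac12,4]$ and equal to $1$ on $[\frac34,3]$, while $\beta=0$ on $[0,\frac14]$ and $\beta=1$ on $[\frac12,\infty)$. The area bound in Assertion~\ref{count} and the curvature bound show that $\varphi$ has compact support in the surface $M$. By (\ref{lapu}),
\begin{equation}\label{lapU}
\left|\Delta U-|\nabla U|^2\right|\le\tfrac12|\nabla U|^2+C_D .
\end{equation}
Multiply by $\varphi^2$ and integrate by parts. On the support of $\varphi$ we have $C_D\le(Td)^{-2}$ and $|\nabla\varphi|\le CT^{-1}(|\nabla U|+d^{-1})$. Therefore
\[
\int_M\varphi^2|\nabla U|^2\le16\int_M|\nabla\varphi|^2+4C_D\int_M\varphi^2\le\frac CT\max_{|i'-i|\le4}n_{i'} .
\]
If $y$ is counted by $n_i$, then $\varphi=1$ on $B(y,\ell(y))$ by (\ref{Ut}). In view of (\ref{lapu}) and (\ref{lapU}), linear interior estimates give, at $y$,
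\[
\delta\eta/\omega\le\ell\,|\nabla U|\le C\|\nabla U\|_{L^2(B(y,\ell))}+CC_D\ell^2 .
\]
The last term is negligible and $\omega(y)^2\le2c^2T$. So each of these disjoint balls contributes at least $1/(Cc^2T)$, and
\[
n_i\le Cc^2\max_{|i'-i|\le4}n_{i'}\qquad\text{for all large }i.
\]
Iterating $\lfloor i/8\rfloor$ times and using (\ref{poly}), we find $n_i\le(Cc^2)^{\lfloor i/8\rfloor}2^{2Ci}$. If $c$ is a small enough universal constant, then $n_i=0$ for large $i$.

Thus there are no steep points near $p$ on either side of $D$, and $|\nabla u|\le\eta$ there. Each point of $\lc$ near $p$ is then the center of a minimal graph of bounded slope over a disk of radius $d/4$. Interior estimates give $|\sigma|\,d\le C$, and Theorem~\ref{t1} is proved. \qed

\section{A family of configurations of necks.}\label{s5}

From here on the notation is independent of the previous sections, and $\R^3=\C\times\R$. Our surface will have sheets numbered $l=0,1,2,\dots$ from the top down. Necks of {\it level} $l\ge1$ join sheet $l-1$ to sheet $l$.

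The following picture motivates the definitions; it is not used in the proofs. Regard $\log|z|$ as time, and a graph $x_3=a+b\log|z|$ as a particle with velocity $b$. A descending block of $7^{j-1}$ particles collides elastically with a block of $7^j$ particles at rest. The light block bounces up, and the heavy block descends with a quarter of the speed. So infinitely many collisions can occur, at times tending to infinity, within a finite total descent. Each collision will be realized by a ring of necks. Additional necks on the $x_3$-axis will create the singularity.

Let $\cJ=\{2,3,\dots\}$ for Theorem~\ref{t2}, and $\cJ=\emptyset$ for Theorem~\ref{t3}. Fix $\theta>0$ small, and then $\lambda$ large depending on $\theta$. Put
\begin{gather*}
N_j=7^j,\quad L_0=1,\quad L_{j+1}=L_j+N_j,\quad s_j=\lambda(1+\theta)^j,\quad R_j=e^{s_j},\quad \epsilon_j=R_j^{-\theta/2},\\
k=\lceil\theta^{-5}\rceil,\qquad n_j=\lceil\theta^2N_j^2\rceil,\qquad m_j=kn_j\ge\theta^{-3}N_j^2 .
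\end{gather*}
Constants $C$, and those in $O(\cdot)$ and $\asymp$, are absolute. We write $\tO(X)$ for a quantity bounded by $s_j^{C(\theta)}X$. For instance, $N_j,m_j=\tO(1)$. When $\lambda$ is large, $\tO(\epsilon_j^{1/2})$ is less than any given negative power of $s_j$, and $\log\tO(1)\le\theta s_j$, for all $j$. For sequences we write $Df_l=f_{l+1}-f_l$ and $\Delta f_l=f_{l+1}-2f_l+f_{l-1}$.

The construction has six groups of unknowns. All our estimates hold uniformly over their ranges. The first three groups, in which $j\ge1$, determine the total sizes of the necks.
\begin{description}
\item[(U1)] Numbers $\rho_j$ with $|\rho_j-\frac14|\le\frac1{50}$. Put $v_0=1$ and $v_j=\rho_jv_{j-1}$. Let $T$ be the sequence with $T_0=0$ and $T_{L_j}=N_jv_j$ for $j\ge0$, affine in between. Its slopes are $1$ and then $(7\rho_{j+1}-1)v_j\in[0.6v_j,0.9v_j]$. So $T$ is concave.
\item[(U2)] Numbers $\widehat\gamma_j\in[\frac14,1]$ for $j\in\cJ$. Put $\gamma_1=1$, $\gamma_{L_j}=\theta v_{j-1}\widehat\gamma_j$ for $j\in\cJ$, and $\gamma_l=0$ otherwise.
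\item[(U3)] Numbers $y_l\in[-1,1]$ for $L_j<l<L_{j+1}$.
\end{description}
For $j\ge0$, define the sequence $x^j$ on $[L_j,L_{j+1}]$ by
\[
x^j_{L_j}=N_jv_j,\qquad x^j_{L_{j+1}}=\gamma_{L_{j+1}},\qquad \Delta x^j_l=\theta v_jy_l/N_j\quad(L_j<l<L_{j+1}).
\]
Put $c^0=0$. For $j\ge1$, let $c^j=T-x^{j-1}$ on $[L_{j-1},L_j]$, let $c^j=x^j$ on $(L_j,L_{j+1})$, and let $c^j=0$ elsewhere. Then $\gamma+\sum_jc^j=T$, and $x^j=\gamma+c^j$ on $[L_j,L_{j+1}]$.

For $j\ge1$ and integers $l\in I_j:=(L_{j-1},L_{j+1})$, put
\[
\mu_l=\min(l-L_{j-1},\,L_{j+1}-l),\qquad \beta_l=-\Delta(\gamma+c^{j-1})_l .
\]
When $j$ is fixed we write $c=c^j$ and $m=m_j$. From $Dx^j=-v_j+O(\theta v_j)$ we get $Dc=7v_j+O(\theta v_j)$ on $[L_{j-1},L_j)$ and $Dc=-v_j+O(\theta v_j)$ on $[L_j,L_{j+1})$. Together with the definitions, this gives on $I_j$
\begin{equation}\label{prof}
\begin{gathered}
c_l\asymp v_j\mu_l,\qquad \sum_{l\ne L_j}\left(|\Delta c_l|+|\beta_l|\right)=O(\theta v_j),\\
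\Delta c_{L_j}=-8v_j+O(\theta v_j),\qquad \beta_{L_j}=-v_{j-1}+O(\theta v_j).
\end{gathered}
\end{equation}

A neck has a level, a position $p\in\C$ and a size $\tau_p>0$; we denote it by $p$. Whenever $\gamma_l>0$, there is a {\it central neck} of level $l$, position $0$ and size $\gamma_l$. For $j\ge1$, {\it ring $j$} has $m$ necks at each level $l\in I_j$, namely
\[
p=R_j\exp\frac{t_l+i\vartheta_p+\zeta_p}{m},\qquad \tau_p=\frac{c_l+a_p}{m},\qquad \vartheta_p\in(\pi l+2\pi\Z)/2\pi m\Z .
\]
This involves two more groups of unknowns for each ring.
\begin{description}
\item[(U4)] Real numbers $t_l$, $l\in I_j$, with $t_{L_j}=0$ and $|Dt_l|\le\sqrt\theta/\mu_l$. Thus $|t_l|\le C\log N_j$.
\item[(U5)] Numbers $a_p\in\R$, $\zeta_p\in\C$ of modulus at most $\epsilon_j^{1/2}$, with mean zero on each level of the ring.
\end{description}
The sizes of all the necks of level $l$ add up to $T_l$.

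The necks of ring $j$ have {\it generation} $j$, and a central neck of level $L_j$ has generation $\max(j-1,0)$. A sheet meets at most one central neck. The generations of the necks on a sheet differ by at most $2$, and $R_{j-2}\ge R_j^{4/5}$. If $p$ has generation $j$, then each of its two sheets meets $\tO(1)$ necks, and
\begin{equation}\label{sep}
\tau_p^{\pm1}=\tO(1),\qquad |p-q|^{-1}=\tO(R_j^{-1})\quad\text{for all other necks $q$ on these sheets.}
\end{equation}
\begin{description}
\item[(U6)] For each neck $p$ of generation $j$, numbers $\varrho'_p,\delta_p\in\C$ of modulus at most $R_j^{-1/2}$. Put $\varrho_p=\tau_p/2+\varrho_p'$.
\end{description}
We impose symmetry under the rotation $z\mapsto e^{2\pi i/k}z$ and the reflection $z\mapsto\bar z$. This means that $\delta_p$ is equivariant, and that $a_p,\zeta_p,\varrho_p'$ are preserved by the rotation and conjugated by the reflection. The unknowns then range over a product $\mathcal K$ of finite-dimensional compact convex sets.

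\section{The period problem.}\label{s6}

\subsection{Weierstrass data.}

A neck $p$ of level $l$ determines a hole $e$ in sheet $l-1$ and an opposite hole $e'$ in sheet $l$, with data
\[
(z_e,\varrho_e,\tau_e)=(p,\varrho_p,\tau_p),\qquad (z_{e'},\varrho_{e'},\tau_{e'})=(p+\delta_p,-\bar\varrho_p,-\tau_p).
\]
We set $p_e=p_{e'}=p$ and $e''=e$. For any hole $e$, put $\D_e=\{|z-z_e|\le|\varrho_e|\}$ and $\omega_e=\varrho_e/(z-z_e)$. Define $\iota_e$ by $\omega_e\cdot\overline{\omega_{e'}\circ\iota_e}=-1$. It maps the exterior of $\D_e$ in the Riemann sphere anticonformally onto the interior of $\D_{e'}$, and $\iota_e^*d\bar z=-\omega_e^2\,dz$. Let $\Omega_l$ be $\C$ minus the interiors of the holes of sheet $l$. Gluing the $\Omega_l$ by the maps $\iota_e$ gives a connected Riemann surface $\Sigma$, with $z$ and $\bar z$ as coordinates on alternate sheets.

We use the spinor form of the Weierstrass representation~\cite{ks}. Let $J(f,g)=(-\bar g,\bar f)$. We look for holomorphic pairs $\Psi=(f,g)$ on the domains $\Omega_l$ such that
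\begin{equation}\label{match}
\Psi=\omega_e\,J\Psi\circ\iota_e\quad\text{on each }\partial\D_e .
\end{equation}
By substitution, (\ref{match}) implies that
\begin{equation}\label{wei}
dW=f^2dz-\overline{g^2dz},\qquad dh=2\re(fg\,dz)
\end{equation}
are globally defined harmonic forms on $\Sigma$. Locally, $(W,h)$ is a conformal minimal immersion with metric $(|f|^2+|g|^2)|dz|$ wherever $\Psi\ne0$.

To solve (\ref{match}), consider the following real-linear system for bounded holomorphic pairs $\Phi_e=(f_e,g_e)$ on the disks $\D_e$:
\begin{equation}\label{lin}
\Phi_e=(1,0)+\sum_{\tilde e\ne e}\omega_{\tilde e}\,J\Phi_{\tilde e'}\circ\iota_{\tilde e}.
\end{equation}
The sum is over the other holes in the sheet of $e$. By (\ref{sep}), $\sum_{\tilde e\neq e}|\omega_{\tilde e}|=\tO(R_j^{-1})\le\frac12$ on $\D_e$, where $j$ is the generation of $e$. So a Neumann series gives a unique uniformly bounded solution, and $\Phi_e=(1,0)+\tO(R_j^{-1})$. For a given hole, each term of the series depends on finitely many unknowns. Hence $\Phi_e$ depends continuously on the point of $\mathcal K$, for the product topology.

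On $\Omega_l$ put $\Psi=(1,0)+\sum_e\omega_eJ\Phi_{e'}\circ\iota_e$. On $\partial\D_e$ this equals $\Phi_e+\omega_eJ\Phi_{e'}\circ\iota_e$. Since $J$ is antilinear and $J^2=-1$, (\ref{match}) holds. By uniqueness, $\Psi(\bar z)=\overline{\Psi(z)}$, and $f$ and $zg$ are invariant under the rotation. Moreover,
\begin{gather}
\Psi=(1,\omega_e)+\tO(R_j^{-1})\quad\text{on }\partial\D_e,\label{onc}\\
\Psi=\Big(1,\sum_e\omega_e\Big)+\tO(R_j^{-4/5})\quad\text{on }\Omega_l.\label{ons}
\end{gather}
In estimates on a whole sheet, $j$ is the generation of any of its necks. In particular, $|f|\ge\frac12$.

Write $\res_e\phi=\frac1{2\pi i}\int_{\partial\D_e}\phi\,dz$. By Cauchy's formula, a holomorphic function $\phi$ on $\Omega_l$ that vanishes at infinity has the primitive
\[
\sum_e\left(\res_e\phi\cdot\log(z-z_e)+K_e\right).
\]
Here $K_e$ is holomorphic outside $\D_e$, vanishes at infinity, and depends linearly on $\phi|_{\partial\D_e}$. Its Laurent series gives $|K_e|\le2|\varrho_e|\sup_{\partial\D_e}|\phi|$. We integrate (\ref{wei}) in this way, using $\phi=f^2-1$, $g^2$, $fg$, and we discard the multiples of $\arg(z-z_e)$. By (\ref{onc}), the resulting single-valued functions on $\Omega_l$ satisfy
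\begin{equation}\label{Wh}
\begin{aligned}
W_l&=z+\sum_e\overline{\varrho_e\omega_e}+\tO(R_j^{-4/5})\log(2+|z|),\\
h_l&=\sum_e2\re(\res_efg)\log|z-z_e|+\tO(R_j^{-4/5}).
\end{aligned}
\end{equation}
The last error tends to zero at infinity.

Let $p$ be a neck of level $l$, with hole $e$ in sheet $l-1$. Let $H_p^*$ be the mean of $h_{l-1}$ on $\partial\D_e$ minus the mean of $h_l$ on $\partial\D_{e'}$, and let
\[
\cF_p^*=\frac{2p}{\tau_p}\left(\overline{\res_ef^2}+\res_eg^2\right).
\]
We impose four sets of equations.
\begin{description}
\item[(E1)] $\res_efg=\tau_p/2$.
\item[(E2)] The mean of $W_{l-1}$ on $\partial\D_e$ equals the mean of $W_l$ on $\partial\D_{e'}$.
\item[(E3)] $\cF_p^*=0$ for every neck in a ring.
\item[(E4)] $H_p^*$ depends only on the level of $p$.
\end{description}
At a central neck, $\res_ef^2=\res_eg^2=0$ by symmetry. So (E1) and (E3) imply that (\ref{wei}) has no periods around the holes, and then nothing was discarded above. They also give $\res_{e'}fg=\tau_{e'}/2$. If all four equations hold, choose constants with $\alpha_l-\alpha_{l-1}=H_p^*$. The maps $(W_l,h_l+\alpha_l)$ then fit together into a minimal immersion $X\colon\Sigma\to\R^3$.

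\begin{proposition}\label{solve}
Equations {\rm(E1)--(E4)} have a solution in $\mathcal K$.
\end{proposition}

The proof occupies the rest of this section. We will rewrite the equations so that each unknown is equated to a continuous function on $\mathcal K$ with values in the range of that unknown. These functions respect the symmetries, so the Schauder--Tychonoff theorem will give a solution.

By (\ref{onc}) and (\ref{Wh}), equations (E1) and (E2) read $\varrho_p'=\tO(R_j^{-1})$ and $\delta_p=\tO(R_j^{-4/5})$. This is the required form for (U6).

Let $A_{pq}=2$ if $p,q$ have the same level, $A_{pq}=-1$ if their levels are adjacent, and $A_{pq}=0$ otherwise. We claim that, everywhere on $\mathcal K$,
\begin{equation}\label{FH}
\begin{aligned}
\cF_p^*&=\sum_{q\ne p}A_{pq}\tau_q\frac p{p-q}+\tO(R_j^{-1/3}),\\
H_p^*&=2\tau_p\log\frac{\tau_p}2+\sum_{q\ne p}A_{pq}\tau_q\log|p-q|+\tO(R_j^{-1/3}).
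\end{aligned}
\end{equation}
The second formula follows from (\ref{Wh}). For the first, square the components of $\Phi_e+\omega_eJ\Phi_{e'}\circ\iota_e$. Only the cross terms have residues, so
\[
\res_eg^2=2\varrho_pg_e(z_e)+\tO(R_j^{-2}),\qquad \res_ef^2=-2\varrho_p\overline{g_{e'}(z_{e'})}+\tO(R_j^{-2}).
\]
By (\ref{lin}), $g_e(z_e)=\frac12\sum_{\tilde e\ne e}\tau_{\tilde e}/(p-p_{\tilde e})+\tO(R_j^{-4/3})$, and likewise for $e'$. This proves (\ref{FH}).

\subsection{The averaged equations.}

Let $\cF^j_l$ and $H^j_l$ be the means of $\cF_p^*$ and $H_p^*$ over level $l$ of ring $j$. By the reflection symmetry, $\cF_l^j$ is real. Up to an error $\tO(\epsilon_j^{1/2})$, we may compute these means from (\ref{FH}) with all the unknowns (U5) equal to zero.

If $p$ is in ring $j$ and $q$ is not, then $|q/p|$ or $|p/q|$ is $O(\epsilon_j)$. These necks contribute $\beta_l+\tO(\epsilon_j)$ to $\cF_p^*$. To $H_p^*$ they contribute $\beta_l\log|p|+\tO(\epsilon_j)$, plus a term that is constant on the level.

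For $q\ne p$ in the same level of the ring, $\re\frac p{p-q}=\frac12$. Now let $q$ run over the level $l'=l\pm1$ of the ring, and put $t=t_{l'}-t_l$ and $\phi=\vartheta_q-\vartheta_p$. Summing a geometric series for $t<0$ and continuing analytically gives
\begin{equation}\label{geo}
\frac1m\sum_qe^{-i\kappa\phi}\frac p{p-q}=\frac{e^{\kappa t}}{1+e^t}\qquad(0\le\kappa<1,\ m\kappa\in\Z).
\end{equation}
Define
\[
b_\kappa(t)=\frac{\sinh((\frac12-\kappa)t)}{2\cosh(t/2)},\qquad G_l=c_lc_{l+1}b_0(Dt_l),\qquad G_{L_{j-1}}=G_{L_{j+1}-1}=0 .
\]
For $\kappa=0$, the right-hand side of (\ref{geo}) is $\frac12-b_0(t)$. Hence
\[
c_l\cF_l^j=c_lE_l+G_l-G_{l-1},\qquad E_l=\beta_l-\tfrac12\Delta c_l-c_l/m+\tO(\epsilon_j^{1/2}).
\]
By (\ref{prof}), $\sum_{l\ne L_j}|E_l|=O(\theta v_j)$ and $E_{L_j}=v_{j-1}(4\rho_j-1+O(\theta))$. The equations $\cF^j_l=0$, $l\in I_j$, are equivalent to
\[
G_l=-\sum_{l'\le l}c_{l'}E_{l'}\ \ (l<L_j),\qquad G_l=\sum_{l'>l}c_{l'}E_{l'}\ \ (l\ge L_j),\qquad \sum_lc_lE_l=0 .
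\]
The sequence $c$ is monotone on each side of $L_j$. So these equations take the form
\[
Dt_l=O(\theta/\mu_l),\qquad \rho_j=\tfrac14+O(\theta),
\]
as required for (U4) and (U1).

We turn to the heights. The product of the distances $|p-q|$ is $m|p|^{m-1}$ over the other necks in the level of $p$ in its ring. It is $|p|^m+|q|^m$ over an adjacent level. Since $|t_l|$, $\log m$ and $|\log\tau_p|$ are at most $s_j$, and $c_l/m=O(\theta^3v_j/N_j)$, we obtain
\begin{equation}\label{Hm}
H_l^j=-\Delta\Big(s_j\gamma+\sum_{j'}\max(s_j,s_{j'})\,c^{j'}\Big)_l+O(\theta^3v_js_j/N_j).
\end{equation}
A level with $L_j<l<L_{j+1}$ consists of necks of rings $j$ and $j+1$. For such a level,
\[
H_l^{j+1}-H_l^j=-\theta s_j\Delta x_l^j+O(\theta^3v_js_j/N_j)=-\frac{\theta^2v_js_j}{N_j}\left(y_l+O(\theta)\right).
\]
So the equation $H_l^{j+1}=H_l^j$ reads $y_l=O(\theta)$, as required for (U3).

The level $l=L_j$, $j\ge1$, consists of necks of ring $j$ and, if $j\in\cJ$, one central neck. For that neck,
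\[
H^*=2\gamma_l\log(\gamma_l/2)-\Delta\Big(\sum_{j'}s_{j'}c^{j'}\Big)_l+O(\theta^3v_js_j).
\]
As $c^{j-1}_{l-1}=v_{j-1}(1+O(\theta))$, we get
\begin{align*}
H_l^j-H^*&=2\gamma_l\left(s_j-\log(\gamma_l/2)\right)-\theta s_{j-1}c_{l-1}^{j-1}+O(\theta^3v_js_j)\\
&=\theta v_{j-1}s_j\left(2\widehat\gamma_j-1+O(\theta)\right).
\end{align*}
So $H_l^j=H^*$ reads $\widehat\gamma_j=\frac12+O(\theta)$, as required for (U2). Level $1$ has a single neck and gives no condition.

\subsection{The oscillating equations.}

It remains to require that the two functions
\begin{equation}\label{two}
mH_p^*-\re(\cF_p^*\zeta_p)\qquad\text{and}\qquad c_l\cF_p^*
\end{equation}
be constant on each level of ring $j$. With the averaged equations, this gives first (E3) and then (E4). If $n_j=1$, it holds by symmetry and the unknowns (U5) vanish. So assume $n_j\ge2$.

Expand (\ref{FH}) to first order in $(a,\zeta)$. The quadratic remainder is $\tO(\epsilon_j)$. The variation of $mH_p^*$ caused by moving $p$ itself cancels against $\re(\cF_p^*\zeta_p)$ to the same accuracy. Up to $\tO(\epsilon_j)$ and constants on each level, (\ref{two}) therefore equals
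\[
\Lambda(a,\zeta)=\left(-Sa+\re(B^T\zeta),\ Ba+P\zeta\right).
\]
The operators are evaluated at $a=\zeta=0$. Writing $c_p$ for the value of $c$ at the level of $p$, and summing over the necks $q\neq p$ of the ring, they are
\begin{gather*}
(Sa)_p=-\sum A_{pq}a_q\log|p-q|-2a_p\left(1+\log\frac{\tau_p}2\right),\qquad (Ba)_p=\sum A_{pq}\frac{c_p}m\frac p{p-q}\,a_q,\\
(P\zeta)_p=-\sum A_{pq}\frac{c_pc_q}{m^2}\frac{pq}{(p-q)^2}(\zeta_p-\zeta_q).
\end{gather*}

\begin{lemma}\label{inv}
On symmetric pairs $(a,\zeta)$ with zero mean on each level, the operator obtained from $\Lambda$ by subtracting the level means has an inverse of norm $\tO(1)$.
\end{lemma}

\begin{proof}
Write $\zeta=\xi+i\eta$, $B_1=\re B$ and $P_1=\re P$. The matrix $P$ is symmetric, so the real inner product of $-\Lambda(a,\zeta)$ with $(a,\zeta)$ is
\[
\mathcal Q=\langle Sa,a\rangle-2\langle B_1a,\xi\rangle-\langle P_1\xi,\xi\rangle-\langle P_1\eta,\eta\rangle .
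\]
We will bound $\mathcal Q$ from below. The operators commute with the rotation by $2\pi/m$. So the Hermitian extension of $\mathcal Q$ splits over the modes $a_p=a_le^{i\kappa\vartheta_p}$, $\xi_p=\xi_le^{i\kappa\vartheta_p}$, $\eta_p=\eta_le^{i\kappa\vartheta_p}$. By symmetry and the zero means, $\kappa\in n_j^{-1}\Z$ and $0<|\kappa|\le\frac12$. By conjugation we may take $\kappa>0$. Since $n_j\ge2$, we have $n_j\le2\theta^2N_j^2$, and so
\begin{equation}\label{kap}
N_j^{-2}\le2\theta^2\kappa .
\end{equation}
We divide inner products by $m$, extend sequences by zero outside $I_j$, and use $\ell^2$ norms in $l$. Any such sequence $\psi$ satisfies
\[
\|\psi/\mu\|\le C\|D\psi\|,\quad |\psi_l|^2\le\mu_l\|D\psi\|^2,\quad |\psi_l|^2\le2\|\psi\|\|D\psi\|,\quad \|D\psi\|\le2\|\psi\|.
\]
The first of these is Hardy's inequality. From now on, $\psi_l=c_l\xi_l$.

{\it The operator $S$.} For an adjacent level, the Fourier series of $\log|1-z|$ gives
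\[
-\sum_qe^{i\kappa\phi}\log|p-q|=\sum_{n\in\Z}(-1)^n\frac{e^{-|t||\kappa+n|}}{2|\kappa+n|}=\frac1{2\kappa}+O(1).
\]
For the level of $p$, use the same series without the signs, subtract the term $-\log(1-e^{-|t|/m})$ that corresponds to $q=p$, and let $t\to0$. This gives
\[
-\sum_{q\ne p}e^{i\kappa\phi}\log|p-q|=\frac1{2\kappa}-\log m+\log|p|+O(1).
\]
Consequently,
\begin{equation}\label{S}
\langle Sa,a\rangle\ge\frac1{2\kappa}\|Da\|^2+2\sum_l(s_j-\log c_l-C)|a_l|^2\ge\frac1{2\kappa}\|Da\|^2 .
\end{equation}

{\it The operator $B_1$.} For an adjacent level, $e^{i\kappa\phi}=-e^{-i(1-\kappa)\phi}$. So (\ref{geo}) and its $t$-derivative give
\[
\frac1m\sum_qe^{i\kappa\phi}\re\frac p{p-q}=-b_\kappa(t),\qquad \frac1{m^2}\sum_qe^{i\kappa\phi}\re\frac{pq}{(p-q)^2}=-b_\kappa'(t).
\]
The second identity also holds for $\kappa=0$. From the first,
\[
\langle B_1a,\xi\rangle=-\frac1m\sum_la_l\bar\psi_l+\sum_lb_\kappa(Dt_l)\left(Da_l\,\bar\psi_l-a_l\,D\bar\psi_l\right).
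\]
By (U4), Hardy's inequality and $N_j^2/m\le\theta^3$,
\begin{equation}\label{B}
|\langle B_1a,\xi\rangle|\le C\sqrt\theta\,\|Da\|\|D\psi\|.
\end{equation}

{\it The operator $P_1$.} On the level of $p$, the identity $\sum_{\nu=1}^{m-1}\sin^2(\pi n\nu/m)/\sin^2(\pi\nu/m)=n(m-n)$, with $n=m\kappa$, gives
\[
\frac1{m^2}\sum_{q\ne p}(1-e^{i\kappa\phi})\frac{pq}{(p-q)^2}=-\frac{\kappa(1-\kappa)}2 .
\]
Hence, with $b_0'$ and $b_\kappa'$ evaluated at $Dt_l$,
\[
-\langle P_1\xi,\xi\rangle=\sum_lc_lc_{l+1}b_0'|D\xi_l|^2+2\sum_l(b_0'-b_\kappa')\re(\psi_l\bar\psi_{l+1})-\kappa(1-\kappa)\|\psi\|^2 .
\]
We have $2(b_0'-b_\kappa')(t)=\kappa+O(\kappa t^2)$ and $\sum\re(\psi_l\bar\psi_{l+1})=\|\psi\|^2-\frac12\|D\psi\|^2$. By Hardy's inequality, the last two terms add up to at least
\[
\kappa^2\|\psi\|^2-\kappa(\tfrac12+C\theta)\|D\psi\|^2.
\]
In the first term, $b_0'\ge\frac14(1-C\theta)\ge(1-C\theta)\kappa(1-\kappa)$. Also, by (\ref{prof}) and then (\ref{kap}),
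\begin{align*}
\sum_lc_lc_{l+1}|D\xi_l|^2&=\|D\psi\|^2+\sum_l\frac{\Delta c_l}{c_l}|\psi_l|^2\\
&\ge(1-C\theta)\|D\psi\|^2-\frac C{N_j}\|\psi\|\|D\psi\|\ge(1-C\theta)\|D\psi\|^2-C\theta\kappa\|\psi\|^2 .
\end{align*}
Adding these estimates, and using $\|\psi\|\ge\frac12\|D\psi\|$ and $\kappa\le\frac12$, we find
\begin{equation}\label{P}
-\langle P_1\xi,\xi\rangle\ge\kappa(\tfrac12-\kappa-C\theta)\|D\psi\|^2+(1-C\theta)\kappa^2\|\psi\|^2\ge\frac\kappa{10}\|D\psi\|^2 .
\end{equation}

The same bound holds for $\eta$. For $\theta$ small, (\ref{S}), (\ref{B}) and (\ref{P}) show that on each mode
\[
\mathcal Q\ge\frac1{4\kappa}\|Da\|^2+\frac\kappa{20}\left(\|D(c\xi)\|^2+\|D(c\eta)\|^2\right).
\]
Since $N_j$, $m$, $\kappa^{-1}$ and $c_l^{-1}$ are all $\tO(1)$, the lemma follows.
\end{proof}

By Lemma~\ref{inv}, the oscillating equations read $(a,\zeta)=\tO(\epsilon_j)$. This is the required form for (U5), and the proof of Proposition~\ref{solve} is complete. \qed

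\section{The proofs of Theorems~\ref{t2} and~\ref{t3}.}\label{s7}

Let $X\colon\Sigma\to\R^3$ be the immersion given by Proposition~\ref{solve}, and let $M=X(\Sigma)$. Since $|f|\ge\frac12$, a divergent path that stays in finitely many sheets has infinite length. A path that visits infinitely many sheets crosses a neck of level $L_j+1$ for every large $j$. These necks are at distance at least $R_j/2$ from the $x_3$-axis. Hence $X$ is complete.

\subsection{Embeddedness.}

Near a neck $p$, (\ref{Wh}) shows that $X$ is close, at scale $\tau_p$, to a vertical catenoid of waist radius $\tau_p$. As $X$ is harmonic, its derivatives are close too. The tangent plane is vertical exactly where $|f|=|g|$. By (\ref{ons}), this happens only along one closed curve in each neck. That curve projects injectively to the boundary of a closed convex disk $Q_p$, which is close to $\{|z-p|\le\tau_p\}$.

Cut $\Sigma$ along these curves. In the interior of the $l$-th piece, $W$ is an orientation-preserving local diffeomorphism, and $W/z\to1$ at infinity. By counting degrees, this piece is the graph of a function $u_l$ over $\C$ minus the interiors of the disks $Q_p$ of levels $l$ and $l+1$. Extend $u_l$ harmonically across these disks. Then $u_{l-1}=u_l$ on the disks of level $l$.

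\begin{assertion}\label{order}
$u_{l-1}>u_l$ outside the disks of level $l$.
\end{assertion}

\begin{proof}
Put $\widehat h_l=\alpha_l+\sum_e\tau_e\log|z-p_e|$, the sum being over the holes of sheet $l$. By (\ref{Wh}) and (E1), $u_l-\widehat h_l\to0$ at infinity, and
\begin{equation}\label{ul}
u_l=\alpha_l+\sum_e\tau_e\log\max(|z-p_e|,|\tau_e|)+\text{error}.
\end{equation}
The error is $O(\tau_p)$ within distance $R_j^{1/2}$ of a neck $p$ of the sheet of generation $j$. Elsewhere it is $\tO(R_j^{-1/3})$.

Let $w=\widehat h_{l-1}-\widehat h_l$. It is superharmonic away from the necks of level $l$. On the circle $|z-p|=\tau_p$ about such a neck, (\ref{FH}) gives $w=2\tau_p\log2+\tO(R_j^{-1/3})\ge\tau_p$. At infinity, $w=-\Delta T_l\log|z|$ plus a bounded function, and $-\Delta T_l\ge0$. So $w$ is bounded below there. By the minimum principle in the plane, $w\ge\min_p\tau_p>0$ outside these circles. In particular, $u_{l-1}-u_l$ has positive lower limit at infinity.

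Next let $q$ be a neck of level $l\pm1$ and generation $j$. The minimum principle applied to $w+\tau_q\log|z-q|$ gives
\[
w\ge\tau_q\log\left(R_j^{1/2}/|z-q|\right)\qquad\text{for }|z-q|\le R_j^{1/2}.
\]
At most one other neck $q'$ of sheets $l-1$ and $l$ is near $q$. If it exists, it has level $l\mp1$ and lies in the same ring, so $\tau_{q'}\asymp\tau_q$. Choose $z_0$ with $|z_0-q|=\tau_q$ and $|z_0-q'|\ge\tau_q$. By (\ref{ul}), on $Q_q$ we have
\[
u_{l-1}-u_l=w(z_0)+O(\tau_q)\ge\tau_q\left(\tfrac12s_j-\log\tau_q-C\right)>0 .
\]
The complement of the disks of levels $l-1,l,l+1$ is connected, and both functions solve the minimal surface equation on it. The maximum principle now proves the assertion.
\end{proof}

Disks of adjacent levels are disjoint, so $u_l>u_{l+2}$ everywhere. It follows that $X$ is injective.

\subsection{The limit plane and the singularity.}

Put $\widehat\alpha_l=\alpha_l+\sum\tau_e\log|p_e|$, the sum being over the non-central holes of sheet $l$. For $j\ge1$ and $L_j\le l<L_{j+1}$, formula (\ref{Hm}) gives
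\[
\widehat\alpha_{l-1}-\widehat\alpha_l=\Delta\left(s_j\gamma+\theta s_{j-1}c^{j-1}\right)_l+O(v_js_j/N_j).
\]
The first term is $O(v_js_j)$, and it vanishes unless $l$ is $L_j$, $L_j+1$ or $L_{j+1}-1$. So the absolute values of these $N_j$ differences add up to $O(v_js_j)$. Since $v_{j+1}s_{j+1}\le\frac13v_js_j$, the sequence $\widehat\alpha_l$ converges. Translate $M$ vertically so that its limit is zero. By (\ref{ul}), on any fixed disk of $\C$,
\begin{equation}\label{ht}
|u_l|\le Cv_js_j\qquad\text{for }L_j\le l<L_{j+1}\text{ and $j$ large.}
\end{equation}
Thus $u_l$ decreases to zero, locally uniformly. It follows that $M$ is properly embedded in $H^+$ and that $\overline M=M\cup\Pi$.

Take a closed disk in $\C-\{0\}$, or any closed disk if $\cJ=\emptyset$. Over it, all but finitely many sheets are disjoint minimal graphs, and they converge smoothly to $\Pi$. Interpolating vertically between consecutive graphs gives a lamination chart. For $\cJ=\emptyset$ this proves Theorem~\ref{t3}. For $\cJ=\{2,3,\dots\}$ it proves item~1 of Theorem~\ref{t2}.

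In the latter case, the waists of the central necks converge to $\vec0$ by (\ref{ht}). If $\lc$ extended to a lamination across $\vec0$, all but finitely many of these curves would lie in disk plaques of one chart. This is impossible, because each has non-zero vertical flux $2\pi\gamma_{L_j}$. Item~2 follows.

For item~3, choose $\theta$ so small that also $(1+\theta)^{1+\ve}\le3^\ve$. It suffices to consider sheets with $L_j\le l<L_{j+1}$ and $j$ large, at points with $|z|\le2$. Since $|f|\ge\frac12$, we have $|\sigma|\le C|(g/f)'|$. If the sheet has no central neck, then (\ref{ons}) and Cauchy's estimate give $|\sigma|\le C$. Otherwise its central neck has size $\gamma\asymp\theta v_j$, and $|z|\ge\gamma/3$. Cauchy's estimate for $|z|\ge2\gamma$, and the closeness to a catenoid for $|z|\le2\gamma$, give $|\sigma|\le C\gamma/|z|^2$. By (\ref{Wh}) and (\ref{ht}), $|X|\le C(|z|+v_js_j)$. Hence
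\[
|\sigma|\,|X|^{1+\ve}\le C(\ve)\left(1+\theta^{-1}v_j^\ve s_j^{1+\ve}\right).
\]
As $v_j\le3^{-j}$ and $s_j=\lambda(1+\theta)^j$, the right-hand side is bounded independently of $j$. This completes the proof of Theorem~\ref{t2}. \qed

\end{document}
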